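\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\def\cF{\mathcal F}\def\fA{\mathfrak A}\def\fS{\mathfrak S}
\def\bG{\mathbf G}\def\bH{\mathbf H}\def\bK{\mathbf K}\def\bL{\mathbf L}
\def\bT{\mathbf T}\def\bU{\mathbf U}\def\bV{\mathbf V}\def\bY{\mathbf Y}
\def\eps{\varepsilon}\def\GG{\mathrm{G}\Gamma_c}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSU}{PSU}

\begin{document}

\title[Splendid Morita equivalences for tame blocks]{Splendid Morita equivalences and Puig's Finiteness Conjecture for tame 2-blocks}
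\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $2$-block of a finite group with dihedral defect groups is splendidly Morita equivalent to a principal block, which determines the source algebras of all such blocks. We then prove Puig's Finiteness Conjecture for all blocks of tame representation type. Along the way we show that the Bonnaf\'e--Rouquier Morita equivalences between $2$-blocks have self-dual endo-permutation sources.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies the blocks with dihedral, semidihedral or generalised quaternion defect groups up to \emph{splendid Morita equivalence}, over an algebraically closed field $k$ of characteristic~$2$.

Puig's Finiteness Conjecture \cite[(38.6)]{The95} predicts that the blocks with a given defect group fall into finitely many splendid Morita equivalence classes. It holds for cyclic groups \cite{Lin96b} and for the Klein four-group \cite{CEKL11}. Koshitani and Lassueur \cite{KL20} classified the \emph{principal} blocks with dihedral defect groups, and the conjecture is known for all principal tame blocks \cite{KLS22}. Recently Koshitani, Lassueur, Tuvay and Y{\i}lmaz \cite{KLTY26} extended the dihedral classification to blocks of \emph{maximal defect}. Our first result removes all such hypotheses.

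\begin{Theorem}\label{A}
Let $n\geq3$. Any block of any finite group with dihedral defect group $D_{2^n}$ of order $2^n$ is splendidly Morita equivalent to exactly one of the principal blocks $B_0(kG')$, where $G'$ is:
\begin{enumerate}
\item[\rm(1)] $D_{2^n}$;
\item[\rm(2)] $\fA_7$, if $n=3$;
\item[\rm(3)] $\PSL_2(q)$ with $(q-1)_2=2^n$;
\item[\rm(4)] $\PSL_2(q)$ with $(q+1)_2=2^n$;
\item[\rm(5)] $\PGL_2(q)$ with $2(q-1)_2=2^n$;
\item[\rm(6)] $\PGL_2(q)$ with $2(q+1)_2=2^n$.
\end{enumerate}
In each of {\rm(3)--(6)}, one odd prime power $q$ with the stated property is fixed.
\end{Theorem}

Our second result settles the conjecture in tame representation type.

\begin{Theorem}\label{B}
Let $P$ be a dihedral, semidihedral or generalised quaternion $2$-group. Then the blocks of finite groups with defect groups isomorphic to $P$ fall into finitely many splendid Morita equivalence classes.
\end{Theorem}

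\begin{Remark}
Splendid Morita equivalences lift, so both theorems also hold over a complete discrete valuation ring with residue field $k$. The proofs use the classification of the finite simple groups. For semidihedral and quaternion defect groups we obtain finiteness, but not a list of the classes.

Up to ordinary Morita equivalence, the dihedral blocks were classified by Erdmann \cite{Erd90} and Macgregor \cite{Mac22}, and we use their result. Donovan's Conjecture for tame blocks was completed in \cite{EEKLS26}, and a proof for all blocks has been announced in \cite{OAI26}. These two statements do not bound source algebras, and we use neither.
\end{Remark}

To prove Theorem~\ref{A} we first construct, by gluing as in \cite{KL20,KLTY26}, a Morita equivalence with an endo-trivial source. We then show that this source is trivial. For this we attach an invariant to each local point of an elementary abelian subgroup, and follow it through a reduction to quasi-simple groups. There we conclude by duality, an idea which comes from the Klein four case \cite{CEKL11}. The same invariant controls the dimension of the source algebra of any tame block.

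The authors of \cite{EEKLS26} name the unknown sources of the Jordan decomposition bimodules as the main obstacle to determining the source algebras of quaternion blocks. The following result supplies what we need. The notation is explained in \S\ref{ss:DL}.

\begin{Theorem}\label{C}
Let $\bH$ be a connected reductive group in odd characteristic, and let $M$ be the Bonnaf\'e--Rouquier bimodule inducing a Morita equivalence between $k\bH^Fe_s^{\bH}$ and $k\bL^Fe_s^{\bL}$. Then every indecomposable summand of $M$ has a self-dual endo-permutation source.
\end{Theorem}

Section~\ref{s:nota} collects the results we quote. The equivalences with endo-trivial source are constructed in Section~\ref{s:stable}. Section~\ref{s:points} introduces our invariant, and Section~\ref{s:red} contains the proof of Theorem~\ref{C} and the reduction. Theorem~\ref{A} is proved in Section~\ref{s:A}. Section~\ref{s:exc} treats three families of isolated blocks, and Theorem~\ref{B} is proved in Section~\ref{s:B}. Since a source algebra determines vertices, sources and generalised decomposition numbers, Theorem~\ref{A} has the following immediate consequence.

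\begin{Corollary}
Blocks with dihedral defect groups of order at least $8$ are splendidly Morita equivalent if and only if they are Morita equivalent. Each of them has a simple trivial source module whose vertices are its defect groups. Its generalised decomposition numbers are those of the corresponding principal block, computed in \cite[\S8]{KL20}.
\end{Corollary}

\section{Notation and quoted results}\label{s:nota}

\subsection{Notation}
Modules are finitely generated left modules, and $(kG,kH)$-bimodules are viewed as $k[G\times H]$-modules. A block and its idempotent are denoted by the same letter, and $l(B)$ is the number of simple $B$-modules. We write $U(Q)$ for the Brauer construction and $\Br_Q$ for the Brauer homomorphism. Our general references are \cite{Lin18,The95}.

A \emph{local point} $\eps$ of a $2$-subgroup $Q\leq G$ is a conjugacy class of primitive idempotents $j\in(kG)^Q$ with $\Br_Q(j)\neq0$. Then $kC_G(Q)\Br_Q(j)$ is the projective cover of a simple module $T_\eps$, which determines $\eps$. The point $\eps$ lies in one block, and we write $D(\eps)$ for a defect group of that block. Some $G$-conjugate of $\eps$ meets any given source algebra of the block. If $j\in(kG)^Q$ is primitive and not local, then $jU$ has no summand with vertex $Q$, for any $kG$-module $U$.

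By \cite{Bro85}, an indecomposable $2$-permutation $kG$-module $U$ has vertex $Q$ if and only if $U(Q)$ has a non-zero projective $k[N_G(Q)/Q]$-summand. In that case $U(Q)$ is indecomposable and determines $U$.

\subsection{Equivalences of block algebras}
A Morita equivalence is \emph{splendid} if it is induced by a $2$-permutation bimodule. Two blocks are splendidly Morita equivalent if and only if their source algebras are isomorphic as interior algebras.

Let $B$ and $B'$ be blocks of $G$ and $G'$ with source idempotents $i$ and $i'$, and put $A=iBi$ and $A'=i'B'i'$. We write $(Q,e_Q)$ and $(Q,e_Q')$ for the Brauer pairs determined by $i$ and $i'$.

\begin{Theorem}[{\cite[Theorem 3.1]{Lin01}, \cite[Theorem 2.1]{Lin96a}}]\label{t:Lin}
Suppose that $B$ and $B'$ have a common defect group $P\neq1$.
\begin{enumerate}
\item[\rm(a)] Suppose that their fusion systems on $P$ agree, and let $M$ be an indecomposable summand of $Bi\otimes_{kP}i'B'$. Then $M$ induces a stable equivalence of Morita type if and only if $M_Q:=e_QM(\Delta Q)e_Q'$ induces a Morita equivalence for all $1\neq Q\leq P$.
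\item[\rm(b)] Suppose that an indecomposable bimodule, projective on both sides, induces a stable equivalence which sends simple modules to simple modules. Then it induces a Morita equivalence.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[Puig; see {\cite[\S\S8.11, 9.11]{Lin18}}]\label{t:Puig}
Suppose that a bimodule with endo-permutation source $V$ induces a Morita equivalence between $B$ and $B'$. Then their defect groups can be identified with one group $P$ so that $A\cong f(\End_k(V)\otimes A')f$ as interior $P$-algebras. Here $f$ is a $P$-fixed idempotent which annihilates no simple module. If $B$ is nilpotent, such an equivalence exists with $B'=kP$, and $V$ is a source of the simple $B$-module.
\end{Theorem}

\begin{Theorem}[Fong reductions; see {\cite[\S6.8]{Lin18}, \cite[\S2]{KLTY26}}]\label{t:Fong}
Let $B$ have defect group $P$ and cover a block $c$ of $K\trianglelefteq G$.
\begin{enumerate}
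\item[\rm(a)] $B$ is splendidly Morita equivalent to a block of the stabiliser of $c$.
\item[\rm(b)] If $c$ is $G$-stable and $P\cap K=1$, then $B$ is Morita equivalent to a block of a central extension of $G/K$ by a group of odd order. The bimodule has an endo-permutation source, namely a source of the simple $k[KP]c$-module.
\end{enumerate}
\end{Theorem}

\subsection{Tame blocks}
We call a non-abelian dihedral, semidihedral or generalised quaternion $2$-group \emph{tame}. We call a $2$-group \emph{subtame} if it is cyclic, a Klein four-group or tame. This class is closed under taking subgroups. A block $B$ with subtame defect group $P$ has $l(B)\leq3$, and $l(B)=1$ exactly when $B$ is nilpotent. For fixed $P$ only finitely many decomposition matrices occur \cite{Bra74,Ols75,Erd90}.

A dihedral group $P$ of order at least $8$ has two conjugacy classes of Klein four-subgroups. They are not fused in the fusion system $\cF$ of $B$, and exactly $l(B)-1$ of them are essential. For $Q\neq1$ the block $e_Q$ is nilpotent, and the Cartan determinant of $B$ is $|P|$.

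\begin{Theorem}\label{t:known}
\begin{enumerate}
\item[\rm(a)] \cite{CEKL11} A block with Klein four defect group $P$ is splendidly Morita equivalent to $kP$, $k\fA_4$ or $B_0(k\fA_5)$.
\item[\rm(b)] \cite{Mac22} A block with defect group $D_{2^n}$, $n\geq3$, is Morita equivalent to one of the blocks listed in Theorem~\ref{A}.
\item[\rm(c)] \cite{Lin96b,KLS22} Puig's conjecture holds for blocks with cyclic defect groups, and for principal blocks with tame defect groups.
\end{enumerate}
\end{Theorem}

\subsection{Modules and complexes}
The \emph{core} of a module is the sum of its non-projective indecomposable summands.

\begin{Theorem}\label{t:mod}
Let $P$ be a $2$-group.
\begin{enumerate}
\item[\rm(a)] \cite[Theorem 1.4]{Ben95} If all involution centralisers in $G$ are $2$-nilpotent, then the stable category of $B_0(kG)$ is the thick subcategory generated by $k$.
\item[\rm(b)] \cite[Theorem 3.7]{Car81} There is a constant $c(P)$ such that every $kP$-module $U$ satisfies
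$\dim\operatorname{core}U\leq c(P)\max_R\dim\operatorname{core}\Res_RU$,
where $R$ runs over the elementary abelian subgroups of $P$.
\item[\rm(c)] \cite[\S5]{CT00} If $P$ is dihedral, then $k$ is the only indecomposable endo-trivial $kP$-module whose restriction to every Klein four-subgroup has core $k$.
\item[\rm(d)] \cite{Bou98} Let $C$ be a bounded complex of permutation $kP$-modules such that, for all $Q\leq P$, the complex $C(Q)$ has homology only in degree $0$. Then $H_0(C)$ is a permutation module.
\end{enumerate}
\end{Theorem}

\subsection{Deligne--Lusztig varieties}\label{ss:DL}
Let $\bH$ be a possibly disconnected reductive group in odd characteristic, and let $F$ be an endomorphism of which some power is a Frobenius map. Let $\bL\bU$ be a Levi decomposition of a parabolic subgroup of $\bH^\circ$, with $\bL$ stable under $F$. The variety
\[
\bY_\bU=\{g\bU\in\bH/\bU\mid g^{-1}F(g)\in\bU F(\bU)\}
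\]
has dimension $\dim\bU-\dim(\bU\cap F(\bU))$, and $\bH^F\times N_\bH(\bL,\bU)^F$ acts on it. Its compactly supported cohomology over $k$ is computed by a complex $\GG(\bY_\bU)$ of $2$-permutation modules in degrees $0,\dots,2\dim\bY_\bU$, whose terms are projective over $k\bH^F$ \cite{Ric94}.

For a semisimple element $s\in\bL^{*F}$ of odd order, $e_s^\bL$ denotes the associated central idempotent of $k\bL^F$. We call its series \emph{regular} if $C^\circ_{(\bH^\circ)^*}(s)\leq\bL^*$.

\begin{Theorem}\label{t:DL}
\begin{enumerate}
\item[\rm(a)] \cite[\S11]{BR03} Let $\bH$ be connected. For a regular series, $H_c^*(\bY_\bU,k)e_s^\bL$ is concentrated in degree $\dim\bY_\bU$. If $C_{\bH^*}(s)\leq\bL^*$, this bimodule induces a Morita equivalence between $k\bH^Fe_s^\bH$ and $k\bL^Fe_s^\bL$.
\item[\rm(b)] \cite[\S3]{BDR17} A $2$-subgroup with a fixed point on $\bY_\bU$ is conjugate to some $\Delta Q$. The complex $\GG(\bY_\bU)(\Delta Q)$ is homotopy equivalent to the complex $\GG(\bY_{C_\bU(Q)})$ of the group $C_\bH(Q)$.
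\item[\rm(c)] \cite[Proposition 4.11, Theorem 4.14]{BDR17} Let $Q$ be a $2$-subgroup of $N_\bH(\bL,\bU)^F$ fixing $e_s^\bL$. Then $\Br_Q(e_s^\bL)$ is a sum of idempotents $e_{s'}$ of $C_\bL^\circ(Q)$ with $s'$ of the same order as $s$. Their series are regular in $C_\bH(Q)$ if that of $s$ is regular in $\bH$. If $Q$ is cyclic and the sum is non-empty, then the series of $s$ contains a $Q$-stable pair $(\bT,\theta)$ with $\bT$ in a $Q$-stable Borel subgroup.
\item[\rm(d)] \cite[\S8]{BR03} Let $\bH$ be connected, let $\bL$ run over the $F$-stable maximal tori, and consider the minimal complexes of projective $k\bH^F$-modules representing the $\GG(\bY_\bU)$. The projective cover of each simple module $S$ occurs in one of them. Let $d(S)$ be the least value of $\dim\bY_\bU$ for which it occurs. If $\dim\bY_\bU=d(S)$, then it can occur only in degree $d(S)$.
\end{enumerate}
\end{Theorem}

We call $d(S)$ the \emph{depth} of $S$.

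\section{Constructing Morita equivalences with endo-trivial source}\label{s:stable}

In this section $B$ has defect group $P\cong D_{2^n}$ with $n\geq3$, and $Z(P)=\langle z\rangle$. We assume:
\begin{equation}\label{hyp}
\text{the block $e_{\langle z\rangle}$ of $C_G(z)$ has source algebra $kP$.}
\end{equation}
By Theorem~\ref{t:known}(b), $B$ is Morita equivalent to $B'=B_0(kG')$ for a group $G'$ listed in Theorem~\ref{A}. As $l(B)=l(B')$, we may identify $P$ with a Sylow $2$-subgroup of $G'$ so that $\cF=\cF_P(G')$. The involution centralisers of $G'$ are $2$-nilpotent, so $B'$ also satisfies \eqref{hyp}.

\begin{Lemma}\label{l:glue}
Let $M$ be an indecomposable summand of $Bi\otimes_{kP}i'B'$ with $M_P\neq0$. Then $M$ induces a stable equivalence of Morita type between $B$ and $B'$.
\end{Lemma}

\begin{proof}
Let $u\in P$ be a fully centralised involution and put $C=C_P(u)$. Thus either $u=z$, or $C$ is a Klein four-group. Both $e_{\langle u\rangle}$ and $e'_{\langle u\rangle}$ have source algebra $kC$, by \eqref{hyp} and Theorem~\ref{t:known}(a). We claim that every indecomposable summand $U$ of $M_{\langle u\rangle}$ has vertex $\Delta C$.

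The Brauer pairs at which $M$ does not vanish are the conjugates of the subpairs of $(\Delta P,e_P\otimes e_P')$; see \cite[\S5]{BP20}. Choose a maximal Brauer pair of $U$ inside $(C\times C,e_C\otimes e_C')$. Its first component is then the graph of a morphism of $\cF$ fixing $u$. As $C_\cF(u)=\cF_C(C)$, we may assume that the pair is $(\Delta Q,e_Q\otimes e_Q')$ with $u\in Q\leq C$.

Let $H$ be the normaliser of this pair in $G\times G'$, and let $H_u$ be the centraliser of $(u,u)$ in $H$. Then $U$ contributes a non-zero projective $k[H_u/\Delta Q]$-summand to $M_Q$. Suppose that $Q<C$. Since $M$ has vertex $\Delta P$, the module $M_Q$ has no projective $k[H/\Delta Q]$-summand. Hence $H\neq H_u$, so some $\cF$-automorphism of $Q$ moves $u$. This forces $u=z$ and $Q$ to be an essential Klein four-group. Modulo $C_G(Q)\times C_{G'}(Q)$, the groups $H$ and $H_u$ are therefore $\fS_3$ and $C_2$.

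Now $M_Q$ is free over the normal subgroup $Q\times1$. If a module is free over a normal $2$-subgroup, then it has a projective summand if and only if its module of coinvariants has one over the quotient group. Indeed, both conditions say that the socle of the group algebra acts non-trivially. The coinvariants of $M_Q$ lie over a block of defect zero of $(C_G(Q)\times C_{G'}(Q))/(Q\times Q)$. Since $H^2(\fS_3,k^\times)=0$, Clifford theory turns them into a $k\fS_3$-module which has no projective summand, but whose restriction to $C_2$ has one. This is impossible, because $k$ is the only non-projective indecomposable $k\fS_3$-module. The claim follows.

Thus each $U$ is a trivial source bimodule with vertex $\Delta C$ between two blocks with source algebra $kC$, and so it induces a Morita equivalence.

For $u=z$ there is only one summand $U$, since $M(\Delta P)$ is indecomposable for $N_{G\times G'}(\Delta P)\leq C_G(z)\times C_{G'}(z)$. So $M_{\langle z\rangle}$ induces a Morita equivalence. By Theorem~\ref{t:Lin}(a) applied to $M_{\langle z\rangle}$, so does $M_Q$ whenever $z\in Q$. For $u\neq z$, each $U$ contributes a non-zero summand to the indecomposable bimodule $M_C$, so again $U$ is unique. Every non-trivial subgroup of $P$ is $\cF$-conjugate to one of those just treated, and Theorem~\ref{t:Lin}(a) applies.
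\end{proof}

\begin{Lemma}\label{l:self}
Let $\Theta$ be a stable self-equivalence of Morita type of $B'$ with $\Theta(k)\cong k$. If $G'\neq\fA_7$, then $\Theta$ sends simple modules to simple modules. If $G'=\fA_7$, the same holds after composing $\Theta$ with a suitable stable self-equivalence induced by a $2$-permutation bimodule.
\end{Lemma}

\begin{proof}
We use the structure of the projective modules given in \cite{Erd77,Erd90}. The case $G'=P$ is trivial.

Let $G'$ be $H=\PSL_2(q)$ or $\PGL_2(q)$, and let $k,S_1,S_2$ be the simple $B_0(kH)$-modules. Put $d=2$ if $q\equiv1\pmod4$, and $d=-1$ otherwise. Then $\hat H^d(H,k)$ is one-dimensional, and a generator $\zeta$ fits into an exact sequence
\[
0\longrightarrow S_1\oplus S_2\longrightarrow\Omega^d(k)\overset{\zeta}{\longrightarrow}k\longrightarrow0 .
\]
The module $K=\Ind_H^{G'}k$ is either $k$ or the unique non-split self-extension of $k$, so $\Theta(K)\cong K$. The stable homomorphisms $\Omega^dK\to K$ form a free module of rank one over $\End(K)=k[G'/H]$, generated by $\Ind\zeta$. Any two generators have isomorphic cones. Hence $\Theta$ fixes $\Ind_H^{G'}(S_1\oplus S_2)$. This module is semisimple and contains all non-trivial simple $B'$-modules.

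Let $G'=\fA_7$, with simple modules $k$, $14$ and $20$. Here $H^2(G',k)$ is one-dimensional, and the kernel $L$ of $\Omega^2(k)\to k$ has composition factors $14,14,20$. There are no non-split extensions between $14$ and $20$, so $20$ is a summand of $L$. Clearly $\Theta(L)\cong L$.

By \cite[Lemma 3.4, Corollary 4.7]{KL20}, a Scott module induces a stable equivalence $\Xi$ from $B'$ to $B_0(k\PSL_2(9))$ with $\Xi(k)=k$. Then $\Xi(L)=S_1\oplus S_2$. The diagonal automorphism $\delta$ of $\PSL_2(9)$ swaps $S_1$ and $S_2$. After composing with $\Xi^{-1}\delta\,\Xi$ if necessary, we may therefore assume that $\Theta$ fixes $20$.

Finally, $\Omega(20)$ is uniserial with factors $k,14,k,20$. We obtain $14$ from it by removing the socle twice and the top once. Up to a shift, each step is the cone of a stable map from or to $k$ or $20$ which is unique up to a scalar. Hence $\Theta$ fixes $14$.
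\end{proof}

\begin{Proposition}\label{p:endotriv}
Under hypothesis \eqref{hyp}, some bimodule with endo-trivial source induces a Morita equivalence between $B$ and $B'$.
\end{Proposition}

\begin{proof}
Fix any Morita equivalence between $B$ and $B'$, and let $S_0$ be the simple $B$-module corresponding to $k$. Let $W$ be the core of $M^*\otimes_BS_0$, with $M$ as in Lemma~\ref{l:glue}.

The Cartan determinant of $B'$ is $|P|$, so taking dimensions identifies the stable Grothendieck group of $B'$ with $\mathbb Z/|P|$. This group is generated by $k$. Hence that of $B$ is generated by $S_0$, and that of $B'$ is also generated by $W$. So $\dim W$ is odd, and $W^*\otimes W=k\oplus Y$ for some $Y$. In every degree,
\[
\hat H^*(G',W^*\otimes W)\cong\widehat{\operatorname{Ext}}{}^*_B(S_0,S_0)\cong\hat H^*(G',k),
\]
so $\hat H^*(G',Y)=0$. The thick subcategory generated by $k$ is closed under duals and tensor products, so it contains $Y$ by Theorem~\ref{t:mod}(a). Hence $Y$ is projective, and $W$ is endo-trivial.

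It follows that $W^*\otimes-$ is a stable self-equivalence of $B'$. Thus $W^*\otimes M^*$ induces a stable equivalence from $B$ to $B'$ sending $S_0$ to $k$. Through the fixed Morita equivalence we view it as a self-equivalence of $B'$. After the modification allowed in Lemma~\ref{l:self}, it sends simple modules to simple modules. By Theorem~\ref{t:Lin}(b), the non-projective summand of the resulting bimodule induces a Morita equivalence. By the Mackey formula its source is a summand of a restriction of $W^*$, transported along a group isomorphism. It is therefore endo-trivial.
\end{proof}

\section{Local points of elementary abelian subgroups}\label{s:points}

From now on $R$ denotes a group of order $2$ or a Klein four-group. For a $kR$-module $U$, let $U_R$ be the sum of its indecomposable summands with vertex $R$. For a local point $\eps$ of $R\leq G$ and $j\in\eps$, put
\[
X(\eps):=\bigoplus_S(jS)_R ,
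\]
where $S$ runs over the simple $kG$-modules up to isomorphism.

We write $X\approx X'$ if $X\cong X'$, or if one of the two is $\Omega^a(k)$ and the other is $\Omega^a(k)^{\oplus3}$ for some $a$. This is an equivalence relation. Let $\eps'$ be a local point of $R'\leq G'$. We say that $\eps$ \emph{reduces to} $\eps'$ if $D(\eps')$ embeds in $D(\eps)$ and $X(\eps)\approx X(\eps')$ under some isomorphism $R\cong R'$. This relation is transitive.

By Dade's theorem, the indecomposable endo-permutation $kR$-modules with vertex $R$ are the $\Omega^a(k)$.

\begin{Lemma}\label{l:endo}
In the situation of Theorem~\ref{t:Puig}, let $R\leq P$ and let $\Omega^a(k)$ be a summand of $\Res_RV$. For each local point $\eps$ of $R$ on $A$ there is a local point $\eps'$ of $R$ on $A'$ with $X(\eps)\cong\Omega^aX(\eps')$. In particular:
\begin{enumerate}
\item[\rm(a)] if $V$ is self-dual, or the equivalence comes from Theorem~\ref{t:Fong}, then $\eps$ reduces to $\eps'$;
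\item[\rm(b)] if $B$ is nilpotent, then $X(\eps)\cong\Omega^a(k)$ for some $a$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $(\End_k(V)\otimes A')(R)\cong\End_k(V)(R)\otimes A'(R)$, and the first factor is a matrix algebra. So $j\in\eps$ is conjugate to the unique local summand of $j_V\otimes j'$, for primitive local idempotents $j_V\in\End_k(V)^R$ and $j'\in(A')^R$. The simple modules of $\End_k(V)\otimes A'$ are the $V\otimes i'S'$, and $j_VV\cong\Omega^a(k)$. Hence $(jS)_R\cong(\Omega^a(k)\otimes j'S')_R$. This proves the first assertion and (b).

If $V$ is self-dual, then so is $\Omega^a(k)$, and we may take $a=0$. In Theorem~\ref{t:Fong}(b), $\Omega^a(k)$ is a source of the simple module of the nilpotent block $k[KR]c$, which has defect group $R$. So again we may take $a=0$, by Theorem~\ref{t:known}(a).
\end{proof}

Let $R\leq H\leq G$. A local point $\tilde\eps$ of $R$ on $kG$ \emph{lies over} a local point $\eps$ of $R$ on $kH$ if it occurs in a primitive decomposition of $j\in\eps$. Every $\tilde\eps$ lies over some $\eps$, and some $\tilde\eps$ lies over any given $\eps$.

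\begin{Lemma}\label{l:Cliff}
Let $K\trianglelefteq G$ with $G/K$ soluble, let $H=KR$, and let $\tilde\eps$ lie over $\eps$.
\begin{enumerate}
\item[\rm(a)] $D(\eps)$ embeds in $D(\tilde\eps)$, and they are isomorphic if $|G:H|$ is odd.
\item[\rm(b)] If $|G:H|=2$ or $D(\tilde\eps)$ is subtame, then $X(\tilde\eps)\approx X(\eps)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The irreducible representations of $R$ over a field of odd order are one-dimensional. Refining a chief series of $G/K$, we are therefore reduced to the three cases below, in which $r$ is an odd prime. Let $j\in\eps$, and let $b$ and $B$ be the blocks containing $\eps$ and $\tilde\eps$. In the first two cases $B$ covers $b$, and (a) is standard.

\smallskip
\emph{Case 1: $|G:H|=2$.} Green's theorem, applied to the $k[H\times R]$-module $kHj$, shows that $j\in\tilde\eps$. The sum of the simple $kG$-modules restricts to the sum of the simple $kH$-modules. So $X(\tilde\eps)\cong X(\eps)$.

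\smallskip
\emph{Case 2: $H\trianglelefteq G$ has index $r$.} The $k[G\times R]$-module $kGj$ has $m\in\{1,r\}$ indecomposable summands. The linear characters of $G/H$ permute them transitively, so they all give the same module $X$. Hence
\[
X(\tilde\eps)^{\oplus m}\cong\bigoplus_S(jS)_R^{\oplus n_S},
\]
where $S$ runs over the simple $b$-modules, $n_S=r$ if $S$ is $G$-stable, and $n_S=1$ otherwise.

If $b$ is not $G$-stable, then $m=n_S=1$. If $b$ is covered by $r$ blocks, then $m=n_S=r$. Otherwise $b$ is stable and $B$ is the only block covering it. Suppose that $b$ has $x$ stable simple modules and $y$ regular orbits of them. Then $l(b)=x+ry$ and $l(B)=rx+y$ are at most $3$, so $r=3$ and $x+y=1$. Thus $n_S$ is constant and one of $b$ and $B$ is nilpotent. Lemma~\ref{l:endo}(b) now gives $X(\tilde\eps)\approx X(\eps)$.

\smallskip
\emph{Case 3: $H=H_0R$, where $H_0\trianglelefteq G$, $|H:H_0|=2$ and $G/H_0$ is dihedral of order $2r$.} Here $C_G(R)\leq H$, so $j$ has exactly one local summand in $(kG)^R$. Thus $X(\tilde\eps)$ can be computed with $j$.

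Let $G_0/H_0$ be the subgroup of order $r$. Simple modules induced from $G_0$ or $H_0$ contribute nothing to $X$. The other simple modules are the unique extensions of the $R$-stable simple modules of $G_0$ or $H_0$. An $R$-stable simple $kG_0$-module is multiplicity-free on $H_0$ and has exactly one $R$-stable constituent. Each $R$-stable simple $kH_0$-module arises exactly once in this way, because $R$ inverts the characters of $G_0/H_0$. So $X(\tilde\eps)\cong X(\eps)$.

The idempotents $b$ and $B$ are $R$-stable blocks of $H_0$ and $G_0$. For the same reason as above, $B$ is the only $R$-stable block of $G_0$ covering $b$. If $D\geq R$ is a defect group of the block $b$ of $H$, it follows that $\Br_D(bB)=\Br_D(b)\neq0$. As $|G_0:H_0|$ is odd, $|D(\tilde\eps)|=|D|$. This proves (a).
\end{proof}

\section{Reduction to isolated blocks of quasi-simple groups}\label{s:red}

The case $t=1$ of part (a) below is Theorem~\ref{C}. The local vanishing of cohomology on which it rests is due to \cite{BR03,BDR17}. The use of representation spheres to obtain relations in the Dade group goes back to \cite{BY07}.

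\begin{Proposition}\label{p:BR}
In the notation of \S\ref{ss:DL}, let $\bH$ be connected and $C_{\bH^*}(s)\leq\bL^*$. Let $t$ be an algebraic automorphism of $\bH$ with $t^2=1$ which commutes with $F$ and stabilises $\bL$, $\bU$ and $e_s^\bL$. Regard $M=H_c^{\dim\bY_\bU}(\bY_\bU,k)e_s^\bL$ as a module for $\Gamma=(\bH^F\times\bL^F)\Delta\langle t\rangle$.
\begin{enumerate}
\item[\rm(a)] $M\otimes_kM^*$ and $M\otimes_kM$ are $2$-permutation $k\Gamma$-modules. Hence the sources of the summands of $M$ are self-dual endo-permutation modules.
\item[\rm(b)] Let $\pi:\bH_{\rm sc}\to\bH$ be the simply connected cover of the derived group, and suppose that $\tilde N:=O^2(\bH^F)$ contains $\pi(\bH_{\rm sc}^F)$. Then each block of $k[\tilde N\langle t\rangle]e_s^\bH$ is Morita equivalent to a block of $(\tilde N\cap\bL)\langle t\rangle$, via a bimodule with self-dual endo-permutation source.
\end{enumerate}
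\end{Proposition}

\begin{proof}
(a) Put $C=\GG(\bY_\bU)e_s^\bL$ and $\mathfrak w=\Lie(\bU)/\Lie(\bU\cap F(\bU))$. A Sylow $2$-subgroup $\Gamma_2$ of $\Gamma$ acts on $\mathfrak w$ through the projection to $\bL^F\langle t\rangle$. For a $2$-subgroup $Q$ of $\bL^F\langle t\rangle$ we have $\dim\bY_{C_\bU(Q)}=\dim\mathfrak w^Q$, because the characteristic of $\bH$ is odd. Apply Theorem~\ref{t:DL}(b),(c) to $\bH\rtimes\langle t\rangle$, and Theorem~\ref{t:DL}(a) to the groups $C_\bH^\circ(Q)$. We find that for every $E\leq\Gamma_2$ the complex $C(E)$ has cohomology only in degree $\dim\mathfrak w^E$.

Thus Theorem~\ref{t:mod}(d) applies to $C\otimes C^*$, and $M\otimes M^*$ is a permutation $k\Gamma_2$-module.

Next, lift $\mathfrak w$ to a complex representation of $\Gamma_2$. Let $\Sigma$ be the reduced chain complex over $k$ of an equivariant triangulation of its one-point compactification. Then $\Sigma(E)$ has homology $k$, in homological degree $2\dim\mathfrak w^E$. So Theorem~\ref{t:mod}(d) applies to $C\otimes C\otimes\Sigma$, whose homology is $M\otimes M$.

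If $V$ is a source of a summand of $M$, then $V\otimes V^*$ and $V\otimes V$ are permutation modules. So $V$ is an endo-permutation module of order at most $2$ in the Dade group.

(b) The map $\pi$ is bijective on $\bU F(\bU)$. By Lang's theorem, every point of $\bY_\bU$ is therefore of the form $h\pi(y)$, with $h\in\bH^F$ and $y$ in the corresponding variety for $\bH_{\rm sc}$, and the coset $h\pi(\bH_{\rm sc}^F)$ is well defined. This gives an equivariant locally constant map $\bY_\bU\to\bH^F/\tilde N$. Hence $M$ is graded by $\bH^F/\tilde N\cong\bL^F/(\tilde N\cap\bL)$.

The idempotents $e_s^\bH$ and $e_s^\bL$ are supported on elements of odd order, so they lie in the identity components of the group algebras. By Marcus's theorem on graded equivalences \cite[Theorem 3.4]{Mar96}, the identity component $M_1$ of $M$ induces a Morita equivalence between $k\tilde Ne_s^\bH$ and $k[\tilde N\cap\bL]e_s^\bL$. It is stable under $\Delta\langle t\rangle$. By the same theorem, its induction to $\tilde N\langle t\rangle\times(\tilde N\cap\bL)\langle t\rangle$ induces a Morita equivalence. The sources are as claimed, by (a) and the Mackey formula.
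\end{proof}

We say that a quasi-simple group $N$ with centre of odd order is \emph{of odd Lie type} if it is a quotient of $\bG^F$, where $\bG$ is simple and simply connected, and $F$ is a Frobenius map over $\mathbb F_q$ with $q$ odd. A block of $N$ is \emph{isolated} if it comes from a block of $k\bG^Fe_s^\bG$ such that $C^\circ_{\bG^*}(s)$ lies in no proper Levi subgroup.

\begin{Remark}\label{r:scalars}
Let $t$ be an automorphism of such a group $N$ with $t^2=1$. By \cite[Theorem 2.5.1, Proposition 4.9.1]{GLS98} there are two possibilities. Either $t$ comes from an algebraic automorphism of $\bG$ of order at most $2$ commuting with $F$, or, up to conjugacy, it comes from a standard endomorphism $F_0$ with $F_0^2=F$. In the second case we may replace $\bG$ by $\bG\times\bG$, with the endomorphism $(x,y)\mapsto(F_0(y),F_0(x))$. This leaves the finite group unchanged, and $t$ becomes the algebraic automorphism which swaps the factors. This device is due to Digne \cite{Dig99}, and Ruhstorfer \cite{Ruh20} applied it to the Jordan decomposition.
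\end{Remark}

\begin{Proposition}\label{p:red}
Every local point of $R$ in a block with subtame defect groups reduces to a local point $\eps$ of a subgroup $R$ of a group $G$ such that one of the following holds:
\begin{enumerate}
\item[\rm(R1)] $D(\eps)$ is cyclic or a Klein four-group;
\item[\rm(R2)] $O_2(G)\neq1$;
\item[\rm(R3)] $D(\eps)$ is tame and $G=NR$, where $N$ is quasi-simple of index at most $2$, and $C_G(N)=Z(N)$ has odd order. The block containing $\eps$ covers a $G$-stable block $b$ of $N$ which is faithful on $Z(N)$. If $N$ is of odd Lie type, then $b$ is isolated.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\nu(G)$ be the product of the orders of the non-abelian composition factors of $G$. It does not increase on passing to subgroups. Among the points to which the given one reduces, choose $\eps$ with $(\nu(G),|G:Z(G)|,|G|)$ lexicographically minimal. Assume that (R1) and (R2) fail. Let $B$ be the block containing $\eps$, with defect group $P\geq R$. Then $P$ is tame and $Z(G)$ has odd order. By minimality, $Z(G)$ acts faithfully on $B$.

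\smallskip
\emph{Step 1: the structure of $G$.} By Theorem~\ref{t:Fong} and Lemma~\ref{l:endo}(a), every block covered by $B$ is $G$-stable, and $P\cap K\neq1$ for every minimal normal subgroup $K/Z(G)$ of $G/Z(G)$. So each such $K$ contains $Z(P)$, and hence $K$ is unique. The group $K/Z(G)$ has even order, and it is not a $2$-group because $O_2(G)=1$. Therefore $K=NZ(G)$, where $N$ is a central product of conjugate components $N_1,\dots,N_m$, and $C_G(N)=Z(G)$.

The normal subgroup $P\cap N$ of $P$ is the direct product of the $m$ non-trivial groups $P\cap N_i$. So either $m=1$, or $m=2$ with $|P\cap N_i|=2$ and $P\cong D_8$. By the Schreier conjecture $G/N$ is soluble. Lemma~\ref{l:Cliff} and minimality give $G=NR$. Every Klein four-subgroup of $P$ contains $Z(P)$, so $G=N\rtimes\langle t\rangle$ for some $t\in R$, possibly $t=1$.

Suppose that $m=2$. Then $t$ swaps $N_1$ and $N_2$, since $P$ is non-abelian. The only simple $B$-module is tensor induced from a simple $kN_1$-module. Every $kC_2$-module is a permutation module, so the restriction of this simple module to $P=C_2\wr C_2$ is a permutation module. By Lemma~\ref{l:endo}(b), $X(\eps)=k$. So $\eps$ reduces to the point $\{1\}$ on $kR$, against minimality. Hence $m=1$.

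\smallskip
\emph{Step 2: passing to a group with connected centre.} Suppose that $N$ is of odd Lie type and $b$ is not isolated. We shall reduce $\eps$ to a point on a group with smaller $\nu$, which is a contradiction. After inflation through a subgroup of odd order, we may take $N=\bG^F/Z(\bG^F)_2$.

Put $\bG'=\bG/Z(\bG)_2$, and let $\bT_0$ be its standard maximal torus. The group $\bH=(\bG'\times\bT_0)/Z(\bG')$ has connected centre. The endomorphisms in Remark~\ref{r:scalars} extend to $\bH$, acting on $\bT_0$ through their field and graph parts. Replacing $\bH$ by $\bH\times\bH$ if necessary, we may assume that $t$ is algebraic.

Let $\tilde N=O^2(\bH^F)$, so that $\tilde N/N$ is abelian of odd order. By Lemma~\ref{l:Cliff}, $\eps$ reduces to a local point of $R$ on $k[\tilde N\langle t\rangle]$. This point lies in a $t$-stable idempotent $e_s^\bH$, where $s$ is not isolated and $\Br_{\langle t\rangle}(e_s^\bH)\neq0$. By Theorem~\ref{t:DL}(c), the series of $s$ contains a $t$-stable pair $(\bT,\theta)$ with $\bT$ in a $t$-stable Borel subgroup.

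\smallskip
\emph{Step 3: a $t$-stable parabolic subgroup.} View $\theta$ as a character of odd order of the cocharacter group of $\bT$. Let $\Phi$ be the root system, and put
\[
\Phi_\theta=\{\alpha\in\Phi\mid\theta(\alpha^\vee)=1\},\qquad \Psi=\Phi\cap\mathbb Q\Phi_\theta .
\]
Then $\Psi$ defines a proper Levi subgroup $\bL$, stable under $F$ and $t$. As $Z(\bH)$ is connected, $C_{\bH^*}(s)\leq\bL^*$.

We claim that $\alpha+t\alpha\notin\mathbb Q\Psi$ for all $\alpha\in\Phi\setminus\Psi$. This is clear if $t$ acts trivially on $\Phi$ or swaps two components. Otherwise $\Phi$ has type $A$, $D$ or $E_6$, and we identify roots with coroots. The components of $\Psi$ have type $A$ or $D$, so $\mathbb Z\Psi/\mathbb Z\Phi_\theta$ is a $2$-group. Hence $\theta$ is trivial on $\mathbb Z\Psi=\mathbb Z\Phi\cap\mathbb Q\Psi$. But $\theta(\alpha+t\alpha)=\theta(\alpha)^2\neq1$, which proves the claim.

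By the claim, a generic $t$-fixed cocharacter of $Z(\bL)$ defines a $t$-stable parabolic subgroup with Levi complement $\bL$. Proposition~\ref{p:BR}(b) and Lemma~\ref{l:endo}(a) now reduce $\eps$ to a point on $(\tilde N\cap\bL)\langle t\rangle$. This group has smaller $\nu$, since $N\cap\bL$ is a proper subgroup of $N$.
\end{proof}

\begin{Lemma}\label{l:isol}
Let $b$ be an isolated block of a group $N$ of odd Lie type, with subtame defect group $D\neq1$. Then one of the following holds.
\begin{enumerate}
\item[\rm(a)] $b$ is the principal block.
\item[\rm(b)] $\bG$ has type $E_7$, and $b$ is one of the two blocks containing the Harish-Chandra series above the cuspidal unipotent characters $E_6[\omega]$ and $E_6[\omega^2]$ respectively, where $\omega$ is a primitive cube root of unity. It is covered by a block of $\bG_{\rm ad}^F$ with dihedral defect groups of order $2|D|$.
\item[\rm(c)] $\bG$ has type $G_2$, $E_6$ or $E_8$, the element $s$ has order $3$, $(q^2-1)_2\leq|D|$, and $D$ does not embed in a dihedral group.
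\end{enumerate}
\end{Lemma}

\begin{proof}
In classical types an isolated element of odd order is trivial, and the only unipotent $2$-block is the principal block \cite[Theorem 21.14]{CE04}.

For the exceptional groups, let $e$ be the order of $q$ modulo $4$. By \cite{Eng00} and \cite[Theorem 1.2]{KM13}, $b$ is attached to an $e$-cuspidal pair $(\bL,\lambda)$ of quasi-central defect, and $D$ contains the image of $Z(\bL)^F_2$. If $\bL=\bG$, then $D=1$. If $Z(\bL)$ has $\Phi_e$-rank at least $2$, then $D$ contains $C_4\times C_2$. Both are excluded, so this rank is $1$.

In the tables of \cite[\S3.2]{Eng00}, the unipotent blocks of rank $1$ are those in (b). In the tables of \cite{KM13}, the isolated non-unipotent blocks of rank $1$ for $e=1$ have $s$ of order $3$, and $(\bG^F,C^\circ_{\bG^*}(s)^F)$ has type
\[
(G_2(q),{}^2A_2(q)),\quad({}^2E_6(q),{}^2A_2(q^3))\quad\text{or}\quad(E_8(q),{}^2E_6(q).{}^2A_2(q)).
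\]
For $e=2$ one takes the Ennola duals. In each case $b$ contains Jordan correspondents of all three unipotent characters of the factor of type $A_2$, tensored in type $E_8$ with a character of defect zero of the other factor. For these characters $\chi$, the quotient $|N|_2/\chi(1)_2$ takes the values $2(q^2-1)_2\geq16$ and $4$. So $|D|\geq2(q^2-1)_2$, and $b$ has a character of height at least $2$. The latter is impossible if $D$ embeds in a dihedral group \cite{Bra74}.
\end{proof}

\section{Proof of Theorem~\ref{A}}\label{s:A}

In this section $R$ is a Klein four-group. We call a local point $\eps$ of $R$ \emph{balanced} if the set of integers $a$ such that $\Omega^a(k)$ is a summand of $X(\eps)$ is stable under $a\mapsto-a$. If $\eps$ reduces to a balanced point, then $\eps$ is balanced. Let $\sigma$ denote twisting by the Frobenius automorphism $x\mapsto x^2$ of $k$, and let $B^*$ be the block dual to $B$.

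\begin{Lemma}\label{l:bal}
Let $\eps$ lie in a block $B$ of $G$. Each of the following conditions implies that $\eps$ is balanced.
\begin{enumerate}
\item[\rm(a)] $T_\eps$ is self-dual, or $C_G(R)$ is a $\{2,3\}$-group.
\item[\rm(b)] $B^*=B^\sigma$, a defect group $P$ of $B$ is dihedral of order at least $8$, and either $l(B)=2$ or the Klein four-subgroups of $P$ are not all $G$-conjugate.
\end{enumerate}
\end{Lemma}

\begin{proof}
Replacing $T_\eps$ by its dual replaces $X(\eps)$ by its dual. Twisting $T_\eps$ by $\sigma$ twists $X(\eps)$ by $\sigma$. Each $\Omega^a(k)$ is stable under $\sigma$ and under the automorphisms of $R$. So $\eps$ is balanced as soon as $T_\eps^*$ is $N_G(R)$-conjugate to a twist of $T_\eps$ by a power of $\sigma$. This gives (a), since $-1$ is a power of $2$ modulo every power of $3$.

In (b), the map $T\mapsto(T^*)^{\sigma^{-1}}$ permutes the pairs $(R,\eps)$ belonging to $B$. It preserves $R$ and the stabiliser of $\eps$ in $N_G(R)$. These pairs form two $G$-classes, one for each class of Klein four-subgroups of $P$. Either hypothesis distinguishes the two classes, so both are fixed.
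\end{proof}

We need the following information on finitely many groups. It is read from the character tables in \cite{Atlas}; for the simple sporadic groups see \cite{Lan78}, and compare \cite[\S\S5.5, 5.7]{Mac22}.

\begin{Lemma}\label{l:spor}
Let $N$ be a sporadic group, a triple cover of one, the Tits group, or an exceptional triple cover of $\fA_6$, $\fA_7$, $\PSU_4(3)$, $\Omega_7(3)$ or $G_2(3)$. Let $b$ be a block of $N$, faithful on $Z(N)$, whose defect group $D$ has order at least $4$ and embeds in a dihedral group. Then $b$ is not nilpotent, and it is determined by $|D|$ and the character of $Z(N)$ which it covers. If $|D|>4$, then $D\cong D_8$, and either $l(b)=2$ or $N$ is one of
\[
3.\fA_6,\quad O'N,\quad He,\quad Suz,\quad Co_1,\quad Fi_{24}',\quad 3.Fi_{24}' .
\]
\end{Lemma}

\begin{Proposition}\label{p:bal}
Every local point $\eps$ of a Klein four-group in a block with dihedral defect groups is balanced.
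\end{Proposition}

\begin{proof}
Let $B$ be the block containing $\eps$, with defect group $P\geq R$. If $B$ is principal, then $T_\eps$ lies in the principal block of $C_G(R)$, which has central defect group $R$. So $T_\eps=k$ and $\eps$ is balanced.

In general we may assume that one of (R1)--(R3) holds. In case (R1), Theorem~\ref{t:known}(a) reduces $\eps$ to a point in a principal block. So let $|P|\geq8$ and $Z(P)=\langle z\rangle$. In case (R2), $z$ lies in $O_2(G)\cap R$ and acts trivially on $X(\eps)$. As $\Omega^a(k)$ is faithful for $a\neq0$, the point $\eps$ is balanced.

Assume (R3), so that $|P\cap N|\geq4$. We first note:
\begin{equation}\label{idx2}
\text{if $G\neq N$, $b$ is not nilpotent and $b^*=b^\sigma$, then $\eps$ is balanced.}
\end{equation}
Indeed, $B$ is then not nilpotent, and the involutions in $R\setminus N$ are not conjugate to $z$. So $l(B)=2$, and Lemma~\ref{l:bal}(b) applies. We now go through the classification of the finite simple groups.

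\smallskip
\emph{Alternating groups.} Let $N=\fA_m$ with $m\geq7$. By Lemma~\ref{l:Cliff}(b) we may replace $G$ by $\fS_m$. Modulo a normal $2$-subgroup, $C_G(R)$ is then a direct product of symmetric groups. Hence $T_\eps$ is self-dual.

\smallskip
\emph{Groups of Lie type.} In characteristic $2$, the block $b$ has maximal defect, because its defect is not zero. By the Gorenstein--Walter theorem, $N/Z(N)$ is then isomorphic to some $\PSL_2(q)$ with $q$ odd, so it falls under another case. The groups ${}^2G_2(q)$ do not occur, since they have abelian Sylow $2$-subgroups and outer automorphism groups of odd order.

If $N$ is of odd Lie type and $B$ is not principal, then we are in case (b) of Lemma~\ref{l:isol}. The two characters in the Harish-Chandra series have degrees in the ratio $q^9$, so $b$ is not nilpotent. The character field of $E_6[\omega]$ is $\mathbb Q(\omega)$ \cite{Gec03}, so $b^*=b^\sigma$. If $G\neq N$, we apply \eqref{idx2}. If $G=N$, we use Lemma~\ref{l:Cliff}(b) to pass to $\bG_{\rm ad}^F$. The block covering $b$ has dihedral defect groups and, as above, two simple modules. So Lemma~\ref{l:bal}(b) applies.

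\smallskip
\emph{The remaining groups.} These are the groups in Lemma~\ref{l:spor}. That lemma shows that $b^*=b^\sigma$. By \eqref{idx2} and Lemma~\ref{l:bal}(b), we may assume that $G=N$ is one of the seven groups displayed there. For $3.\fA_6$ we have $C_G(R)=Z(G)\times R$, and Lemma~\ref{l:bal}(a) applies.

In the other cases $P$ is a defect group of a block of $C_G(z)$ of non-maximal defect. So $C_G(z)/Z(G)$ is not $2$-constrained, and by \cite[Table 5.3]{GLS98} it is as follows.
\[
\begin{array}{c|c}
G/Z(G)&C_G(z)/Z(G)\\ \hline
O'N&4.\PSL_3(4).2\\
He&2^2.\PSL_3(4).2\\
Suz&(2^2\times\PSL_3(4)).2\\
Co_1&(2^2\times G_2(4)).2\\
Fi_{24}'&2.Fi_{22}.2
\end{array}
\]
For $O'N$, the group $R$ induces a graph-field automorphism of $\PSL_3(4)$, whose fixed points form $\PSU_3(2)$. So $C_G(R)$ is a $\{2,3\}$-group, and Lemma~\ref{l:bal}(a) applies.

For $He$, $Suz$ and $Co_1$, one Klein four-subgroup of $P$ is $O_2(C_G(z))$, and the other has a smaller centraliser. For $Fi_{24}'$, one is the centre of a subgroup $2^2.\PSU_6(2)$ of $2.Fi_{22}$. The other induces an outer automorphism of $Fi_{22}$, so its centraliser does not involve $\PSU_6(2)$. In all these cases the two Klein four-subgroups are not $G$-conjugate, and Lemma~\ref{l:bal}(b) applies.
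\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
We use induction on $n$. Let $B$ have defect group $P\cong D_{2^n}$ with centre $\langle z\rangle$. The nilpotent block $e_{\langle z\rangle}$ dominates a nilpotent block of $C_G(z)/\langle z\rangle$ with defect group $P/\langle z\rangle$. Its simple module has trivial source, by induction or by Theorem~\ref{t:known}(a). So \eqref{hyp} holds by Theorem~\ref{t:Puig}. By Proposition~\ref{p:endotriv}, $B$ is Morita equivalent to a listed principal block $B'$ via a bimodule with endo-trivial source $V$.

Let $R\leq P$ be a Klein four-group, and let $\Omega^a(k)$ be the core of $\Res_RV$. By Lemma~\ref{l:endo} there are local points $\eps$ in $B$ and $\eps'$ in $B'$ with $X(\eps)\cong\Omega^aX(\eps')$. Both are balanced by Proposition~\ref{p:bal}. Moreover $k$ is a summand of $X(\eps')$, because $T_{\eps'}=k$. A non-empty finite set of integers has at most one centre of symmetry, so $a=0$. By Theorem~\ref{t:mod}(c), $V=k$, and the equivalence is splendid.

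The listed blocks are pairwise inequivalent, and their classes do not depend on the choice of $q$, by \cite[Theorem 1.1]{KL20}.
\end{proof}

\section{The isolated blocks of $G_2$, $E_6$ and $E_8$}\label{s:exc}

From now on $n$ is fixed, and \emph{bounded} means bounded in terms of $n$.

\begin{Lemma}\label{l:O2}
Let $B$ be a block of $G$ with subtame defect group $P$ of order at most $2^n$. If $P$ embeds in a dihedral group, or if $O_2(G)\neq1$, then the source algebras of $B$ have bounded dimension.
\end{Lemma}

\begin{proof}
The first case follows from Theorems~\ref{A} and~\ref{t:known}. Otherwise $P$ is semidihedral or quaternion. Then $O_2(G)$ has cyclic centre, so $Z=Z(P)$ is central in $G$. For each $Q\leq P$, the group $C_G(Q)/Z$ is normal of $2$-power index in $C_{G/Z}(QZ/Z)$. Hence $kG\to k[G/Z]$ is a strict semicovering of $P$-algebras, and it maps source idempotents to source idempotents \cite[\S3]{KP90}, \cite{Pui01}. So a source algebra of $B$ has twice the dimension of a source algebra with defect group $P/Z$, and the first case applies.
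\end{proof}

The Jordan decomposition does not simplify the blocks in Lemma~\ref{l:isol}(c), so we bound them directly. Assume that (R3) holds, that $b$ is such a block, and that $|D(\eps)|\leq2^n$. By inflation and Remark~\ref{r:scalars} we may write $G=\bH^F$, where $\bH^\circ$ is $\bG$ or $\bG\times\bG$ and $|\bH:\bH^\circ|\leq2$. The characteristic of $\bH$ is not $3$, since $s$ has order $3$. As $(q^2-1)_2$ is bounded, so is $|\bT^F|_2$ for every $F$-stable torus $\bT$.

In the next two lemmas, $Q$ is any subgroup of $R$ and $\bK=C^\circ_\bH(Q)$. The varieties $\bY_\bU$ are those of $\bK$ attached to maximal tori. Only finitely many root data occur for $\bK$, and $C_G(Q)/\bK^F$ is a $2$-group of bounded order. The first proof adapts the proof of the orthogonality relations in \cite[\S6]{DL76}.

\begin{Lemma}\label{l:pair}
Let $\bT\bU$ and $\bT'\bU'$ be Borel subgroups of $\bK$, with $\bT$ and $\bT'$ stable under $F$. Let $e_\theta$ be the block of $k\bT^F$ containing a character $\theta$ with $\theta^3=1$. Then the cohomology of $\GG(\bY_\bU)e_\theta\otimes_{k\bK^F}\GG(\bY_{\bU'})$ has bounded dimension.
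\end{Lemma}

\begin{proof}
Fibrations in affine spaces only shift cohomology. So we may replace $\bY_\bU$ by $\{g\in\bK\mid g^{-1}F(g)\in F(\bU)\}$, and likewise for $\bU'$. By the K\"unneth formula, we must bound the $e_\theta$-part of the cohomology of
\[
\{(x,x',y)\in F(\bU)\times F(\bU')\times\bK\mid xF(y)=yx'\}.
\]
Stratify this variety by the Bruhat cell $\bT\bU w\bU'$ containing $y$, where $w\bT'w^{-1}=\bT$. Up to another fibration in affine spaces, we may use coordinates $y=\tau uwu'$ on a stratum. Put
\[
\lambda=\tau^{-1}F(\tau),\qquad x_1=\tau^{-1}xF(\tau u\tau^{-1})\tau,\qquad x_1'=x'F(u')^{-1}.
\]
Then $x_1\in F(\bU)$ and $x_1'\in F(\bU')$, and the equation becomes
\[
x_1\lambda F(w)=uwu'x_1' .
\]
Let $\bV$ be the variety of its solutions $(x_1,x_1',u,u',\lambda)$. The group $\bT^F$ acts by translating $\tau$ and fixes the other new coordinates. So the stratum is the pull-back of the Lang covering of $\bT$ along $\lambda:\bV\to\bT$.

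The $e_\theta$-part of its cohomology is that of a local system on $\bV$ with $|\bT^F|_2$ composition factors. Each factor is the pull-back of a Kummer local system of order dividing $3$, and hence a summand of the direct image of $k$ from $\bV'=\{(v,\mu)\in\bV\times\bT\mid\mu^3=\lambda(v)\}$. It remains to bound $\dim H_c^*(\bV',k)$.

Up to a translation of $\lambda$, the equation depends only on the root datum, on the four positive systems given by $\bU$, $F(\bU)$, ${}^w\bU'$ and ${}^wF(\bU')$, and on the image of $F(w)w^{-1}$ in the Weyl group. So $\bV'$ is a geometric fibre of one of finitely many affine schemes of finite type over $\mathbb Z[1/6]$. The constructibility and base change theorems for compactly supported cohomology give the bound.
\end{proof}

\begin{Lemma}\label{l:coh}
The $k\bK^F$-modules $\Br_Q(b)H_c^*(\bY_\bU,k)$ have bounded length.
\end{Lemma}

\begin{proof}
The idempotent $\Br_Q(b)$ is a sum of boundedly many blocks of $\bK^F$, whose defect groups embed in $D(\eps)$. Let $c$ be the sum of the blocks which occur in it or in its dual. Let $C_\bU$ be the minimal complex of projective modules representing $c\,\GG(\bY_\bU)$. By Theorem~\ref{t:DL}(c) and Lemma~\ref{l:pair}, every $C_\bU\otimes_{k\bK^F}C_{\bU'}$ has cohomology of bounded dimension.

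The Euler characteristic of $C_\bU$ has character $c\sum_\theta R_\bT^\bK(\theta)$. This character is self-dual, and its multiplicities are bounded in terms of the Weyl group. Only finitely many decomposition matrices occur, so its coefficients on the projective covers $P_S$ are bounded. By Theorem~\ref{t:DL}(d), the depth $d(S)$ can be read from these coefficients. In particular $d(S^*)=d(S)$.

We show by induction on $d(S)$, which is bounded, that the multiplicity $[H^*(C_{\bU'}):S]$ is bounded for all $\bU'$. Assume this for all depths less than $d$, and let $C=C_\bU$ with $\dim\bY_\bU=d$. Only modules $P_S$ with $d(S)\leq d$ occur in $C$.

If $d(S)=d$, then $P_S$ can occur only in $C^d$, so its multiplicity is bounded. If $d(S)<d$, then by minimality the multiplicity of $P_S$ in $C^m$ is at most $[H^m(C):S]+[C^{m+1}:S]$. Descending from $m=2d$, we see that all terms of $C$ have bounded length.

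The cohomology of $P_S\otimes_{k\bK^F}C_{\bU'}$ has dimension $[H^*(C_{\bU'}):S^*]$. By induction, $C^m\otimes_{k\bK^F}C_{\bU'}$ therefore has bounded cohomology for $m\neq d$. Since the same holds for $C\otimes_{k\bK^F}C_{\bU'}$, it also holds for $m=d$. Every $P_S$ with $d(S)=d$ occurs in such a term $C^d$, and the induction is complete.
\end{proof}

\begin{Lemma}\label{l:alg}
Let $\Lambda$ be a self-injective algebra whose projective indecomposable modules have bounded length. Let $C$ be a complex of $\Lambda$-modules in a bounded range of degrees, with cohomology of bounded length.
\begin{enumerate}
\item[\rm(a)] If the cores of all terms but one have bounded length, then so has the core of the remaining term.
\item[\rm(b)] If the cores of all terms have bounded length, and $C$ has no non-zero contractible summand with projective terms, then all terms have bounded length.
\end{enumerate}
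\end{Lemma}

\begin{proof}
(a) In the stable category, shifts and cones of modules of bounded length have cores of bounded length. The remaining term is obtained from the other terms and the cohomology modules by boundedly many such operations.

(b) The hypothesis implies that the differential maps $C^{m-1}$ to zero in the top of the projective part of $C^m$. So the length of this top is at most the sum of the lengths of $H^m(C)$ and $C^{m+1}$. Now use descending induction on $m$.
\end{proof}

\begin{Proposition}\label{p:exc}
In this situation $X(\eps)$ has bounded dimension.
\end{Proposition}

\begin{proof}
Let $B$ be the block containing $\eps$. For a local point $\delta$ in $B$ of a subgroup $Q\leq R$, choose $j_\delta\in\delta$ and put $U_\delta=\Ind_{G\times Q}^{G\times R}(kGj_\delta)$. These are the indecomposable $2$-permutation $B\otimes kR$-modules with vertex $\Delta Q$. It suffices to bound the length of $U_\eps$.

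Let $d(\eps)$ be the least depth of a constituent of the restriction of $T_\eps$ to $C_\bH^\circ(R)^F$. We use induction on $|R|$, and then on $d=d(\eps)$. The induction starts from the projective indecomposable $B$-modules, which have bounded length.

Choose a Borel subgroup $\bT_R\bU_R$ of $C_\bH^\circ(R)$ realising the depth $d$. There is an $R$-stable Borel subgroup $\bT\bU$ of $\bH^\circ$ with $\bT=C_{\bH^\circ}(\bT_R)$ and $C_\bU(R)=\bU_R$. For $|R|=2$ this is \cite[Th\'eor\`eme 1.8]{DM94}. If $R=\langle t,z\rangle$ with $z\in N$, then $C_{\bH^\circ}(t)$ is connected, because $\bH^\circ$ is simply connected. Hence $\bT_R$ is a maximal torus of $C_{\bH^\circ}(t)$ containing $z$. We enlarge $\bT_R\bU_R$ to a Borel subgroup of $C_{\bH^\circ}(t)$ and apply the first case.

Let $C$ be the complex of $k[G\times R]$-modules obtained from $B\,\GG(\bY_\bU)$ by removing all contractible summands, where $\bY_\bU$ is now the variety of $\bH$. By Theorem~\ref{t:DL}(b), its terms are sums of modules $U_\delta$. For each $Q\leq R$, regard $C(\Delta Q)$ as a complex of modules for $(C_G(Q)\times R)/\Delta Q$. By Lemma~\ref{l:coh}, its cohomology has bounded length.

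The projective summands of the terms of $C(\Delta Q)$ correspond to the summands with vertex $\Delta Q$ of the terms of $C$. A map between two of the latter is an isomorphism as soon as its Brauer construction is one. So $C(\Delta Q)$ has no contractible summand with projective terms.

For $Q=R$ all terms are projective. Hence Lemma~\ref{l:alg}(b) bounds the number of summands with vertex $\Delta R$ in $C$. For $1<Q<R$, the non-projective summands in $C(\Delta Q)$ come from those with vertex $\Delta R$. They have the form $kC_G(Q)\Br_Q(j_\delta)$, where $\Br_Q(j_\delta)$ belongs to a local point of $R$ on $kC_G(Q)$. Their lengths are bounded by Lemma~\ref{l:O2}. So Lemma~\ref{l:alg}(b) also bounds the number of summands with vertex $\Delta Q$.

By Theorem~\ref{t:DL}(b),(d), the module $U_\eps$ occurs in $C^d$, while every $U_\delta$ with vertex $\Delta R$ occurring in another degree has $d(\delta)<d$. By induction, the core of $C^m$ has bounded length for $m\neq d$. Lemma~\ref{l:alg}(a) now bounds the length of $U_\eps$.
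\end{proof}

\section{Proof of Theorem~\ref{B}}\label{s:B}

\begin{Proposition}\label{p:bound}
If $D(\eps)$ is subtame of order at most $2^n$, then $\dim X(\eps)$ is bounded.
\end{Proposition}

\begin{proof}
The dimension of $X(\eps)$ is at most that of a source algebra, and $\approx$ changes dimensions by a factor of at most $3$. By Proposition~\ref{p:red} and Lemma~\ref{l:O2}, we may assume that (R3) holds and that $P=D(\eps)$ is semidihedral or quaternion. We may also disregard finitely many groups $N$. This removes the groups of Lemma~\ref{l:spor}. It also removes the groups of Lie type in characteristic $2$, where $b$ has maximal defect and so $|N|_2\leq2^n$.

The groups ${}^2G_2(q)$ do not occur, as before. Nor does $\fA_m$ for $m\geq7$, because the defect groups of $\fA_m$ and $\fS_m$ are Sylow $2$-subgroups of alternating or symmetric groups, and these are never semidihedral or quaternion.

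So $N$ is of odd Lie type, and Lemma~\ref{l:isol} applies. In case (a), $\eps$ lies in the principal block, and we use Theorem~\ref{t:known}(c). In case (b), $b$ is not nilpotent, so $P\cap N$ is dihedral or a Klein four-group. Then $P=(P\cap N)R$ is generated by involutions, which is impossible. Case (c) is Proposition~\ref{p:exc}.
\end{proof}

The next lemma is due to Puig; see \cite{KOW00}. We include a short proof.

\begin{Lemma}\label{l:rigid}
There are only finitely many source algebras with a given defect group $P$ and a given dimension, up to isomorphism of interior $P$-algebras.
\end{Lemma}

\begin{proof}
A source algebra $A$ is a permutation $k[P\times P]$-module, so we may fix its bimodule structure. The associative bimodule homomorphisms $A\otimes_{kP}A\to A$ form an affine variety, on which the group of bimodule automorphisms acts. At a source algebra, the tangent space modulo that of the orbit is a subquotient of the second Hochschild cohomology of $A$ relative to $kP$. This vanishes, because the multiplication $A\otimes_{kP}A\to A$ splits as a map of $(A,A)$-bimodules. So the orbit is open, and a variety has only finitely many open orbits.
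\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By Theorem~\ref{A} we may assume that $P$ is semidihedral or quaternion, of order $2^n$. Put $Z=Z(P)$, and let $A=iBi$ be a source algebra of a block $B$ of $G$ with defect group $P$. The Cartan invariants of $B$ are bounded. By Lemma~\ref{l:rigid}, it therefore suffices to bound $\dim iS$ for each simple $B$-module $S$.

\smallskip
\emph{Step 1.} Let $Q<P$ with $N_P(Q)=C_P(Q)$. We claim that no simple $A(Q)$-module $T$ has a free $k[N_P(Q)/Q]$-summand. Since $A^P$ is local and $A(P)\neq0$, the ideal $\Tr_Q^P(A^Q)$ is nilpotent. Its image under $\Br_Q$ is $\Tr_1^{N_P(Q)/Q}(A(Q))$, which in turn maps onto $\Tr_1^{N_P(Q)/Q}(\End_k(T))$. A free summand of $T$ would give a non-zero idempotent in the latter, and the claim follows. In particular, $iS$ has no free $kP$-summand.

\smallskip
\emph{Step 2.} For a non-trivial elementary abelian subgroup $R\leq P$, let $m(R)$ be the number of local idempotents in a primitive decomposition of $i$ in $A^R$. This is the sum of the dimensions of the simple $A(R)$-modules, of which there are at most three. We claim that $m(R)$ is bounded.

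The algebra $A(Z)$ is a source algebra of a block of $C_G(Z)$, so its dimension is bounded by Lemma~\ref{l:O2}. If $Z\leq R$, then $m(R)\leq\dim A(Z)$.

Otherwise $|R|=2$, and $E=RZ=N_P(R)$ is a Klein four-group. A simple $A(R)$-module has the form $\Br_R(i)T$ for a simple $kC_G(R)$-module $T$. It is the direct sum of the modules $\Br_R(j)T$, where $j$ runs over a primitive decomposition of $i$ in $A^E$. If $j$ is not local, then $\Br_R(j)T$ is free over $E/R$, and so it is zero by Step 1. If $j$ is local, then $\Br_R(j)$ belongs to a local point of $E$ on $kC_G(R)$, and $\dim\Br_R(j)T$ is bounded by Lemma~\ref{l:O2}. There are $m(E)$ such idempotents $j$, and the claim follows.

\smallskip
\emph{Step 3.} By Step 2 and Proposition~\ref{p:bound}, $(\Res_RiS)_R$ has bounded dimension for every non-trivial elementary abelian $R\leq P$. If $|R|=2$, this module is the core of $\Res_RiS$. If $|R|=4$, the other summands of the core have the form $k[R/Q]$ with $|Q|=2$. Their number is bounded, since each contributes to $(\Res_QiS)_Q$.

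By Theorem~\ref{t:mod}(b), the core of the $kP$-module $iS$ has bounded dimension. By Step 1, this core is $iS$ itself.
\end{proof}

\end{document}
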